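\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\CC{\mathcal{C}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\ve{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\ov{\overline}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Large solutions of perturbed mKdV equations]{Large solutions of non-integrable defocusing mKdV equations scatter to the integrable flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q53, 35B40, 35Q15, 37K15}
\keywords{Modified Korteweg-de Vries equation, asymptotic completeness, Riemann-Hilbert problem, Morawetz estimate}

\begin{abstract}
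We consider the equation $u_t+u_{xxx}=(2u^3+g(u))_x$ with a defocusing nonlinearity such that $g(u)=O(u^{10})$, for instance $g(u)=cu^{11}$ with any $c>0$. We prove that every smooth solution of finite variance, however large, obeys the sharp dispersive bound and converges on the whole line to a solution of the integrable modified Korteweg-de Vries equation. The resulting wave operator is a bijection of the entire phase space and conjugates the two flows. The proof combines two interaction Morawetz estimates and a pseudo-conformal inequality with an a priori bound on the transmission coefficient along the non-integrable flow.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the behavior, as $t\to\infty$, of real solutions of
\begin{equation}\label{eq}
u_t+u_{xxx}=f(u)_x,\qquad f(u)=2u^3+g(u),\qquad x\in\R,
\end{equation}
where $g$ is of higher order at the origin. For $g=0$ this is the defocusing modified Korteweg-de Vries (mKdV) equation. Its long-time asymptotics were established by Deift and Zhou \cite{DZ93} through the steepest descent analysis of a Riemann-Hilbert (RH) problem, and extended to weighted Sobolev data by Chen and Liu \cite{CL}. A solution splits into a dispersive wave with a logarithmically corrected phase and a self-similar front governed by the second Painlev\'e equation. The front belongs to the family of solutions with initial data $a\delta(x)+b\,\mathrm{p.v.}(1/x)$ constructed by Dunst and Kokocki \cite{DK}. These results hold for large data and rest on integrability, so one would like to know whether the same picture holds when $g\neq0$.

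The known answers require a small parameter. Small solutions were studied without inverse scattering in \cite{HN}, \cite{GPR} and \cite{HG}; the last paper allows $g(u)=O(|u|^p)$ for any $p>3$. For the cubic Schr\"odinger equation, Deift and Zhou \cite{DZ02} developed a perturbation theory in which the data may be large, but the coupling constant is small in terms of the data. They showed that the perturbed flow is then conjugate to the integrable one. Chen, Liu and Tian \cite{CLT} used this perturbative scheme to find the asymptotics of a perturbed mKdV equation. Large data scattering is known for defocusing powers of degree at least five \cite{Do}, \cite{FLPV}, where the cubic term is absent and the limiting dynamics is linear.

Our aim is to remove the small parameter. We assume throughout that
\begin{equation}\label{H}
g\in C^\infty(\R),\qquad g(u)=O(u^{10})\ \text{ as }u\to0,\qquad f(u)/u^2\ \text{ is nondecreasing}.
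\end{equation}
Let $\X$ be the space of real functions $u\in\bigcap_N H^N(\R)$ with $xu\in L^2(\R)$, equipped with the norms $\|u\|_{H^N}+\|xu\|_2$. By \cite{Ka}, the equation \eqref{eq} generates a global flow $S_t$ on $\X$, which is also continuous in each $H^N$ with $N\ge2$. We write $S^0_t$ for the flow with $g=0$, and we put
\[
\lambda=\lambda(t,x):=t^{-1/3}\<xt^{-1/3}\>^{-1/4}.
\]

\begin{theorem}\label{main}
Assume \eqref{H}. For every $u_0\in\X$ the limit
\[
\Omega(u_0):=\lim_{t\to\infty}S^0_{-t}S_tu_0
\]
exists in $\X$. The map $\Omega:\X\to\X$ is a bijection and $\Omega\circ S_t=S^0_t\circ\Omega$. The solutions $u(t)=S_tu_0$ and $u^+(t)=S^0_t\Omega(u_0)$ have the same integral and, for $t\ge1$, $x\in\R$, $N\ge0$ and $\ve>0$, they satisfy
\begin{gather}
|u(t,x)|\lesssim \lambda(t,x),\label{sharp}\\
\|u(t)-u^+(t)\|_\infty\lesssim t^{-1+\ve},\qquad \|u(t)-u^+(t)\|_{H^N}\lesssim t^{-1/3+\ve}.\label{conv}
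\end{gather}
\end{theorem}

The uniform error in \eqref{conv} is much smaller than the leading terms of the mKdV asymptotics. The main theorem of \cite{CL} gives the two formulas below for every mKdV solution with data in $H^2\cap L^2(x^2dx)$. Applying it to $u^+$, we obtain them for \eqref{eq}.

\begin{corollary}
Let $u_0\in\X$, let $r_+$ be the reflection coefficient of $\Omega(u_0)$ and let $\kappa:=-\frac1{2\pi}\ln(1-|r_+|^2)$. There is a real function $\phi$, determined by $r_+$, such that
\[
u(t,x)=\sqrt{\frac{\kappa(k_0)}{3tk_0}}\cos\big(16tk_0^3-\kappa(k_0)\ln(192tk_0^3)+\phi(k_0)\big)+o(t^{-1/2}),
\]
uniformly for $k_0=\sqrt{-x/(12t)}$ in compact subsets of $(0,\infty)$. Uniformly for bounded $xt^{-1/3}$,
\[
u(t,x)=(3t)^{-1/3}v\big(x(3t)^{-1/3}\big)+o(t^{-1/3}),
\]
where $v''=yv+2v^3$ and $v(y)/\mathrm{Ai}(y)\to\tanh\int u_0\,dx$ as $y\to\infty$.
\end{corollary}

As in \cite{DZ02}, we follow the reflection coefficient of $u(t)$ along the perturbed flow. Its equation can be integrated up to $t=\infty$ once the solution is known to decay and the modulus of the coefficient is known to stay away from one. In the perturbative theory both facts come from a bootstrap argument started by the small parameter. Here they must be proved a priori. The first one is supplied by the next theorem, in which
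\[
Ju:=xu-3tu_{xx}+3tu^3,\qquad D(t):=t^{-2}\|Ju\|_2^2+\int(36u^2u_x^2+9u^6)\,dx .
\]

\begin{theorem}\label{apriori}
Assume \eqref{H} and let $u(t)=S_tu_0$ with $u_0\in\X$. Then $u(t)$ is bounded in every $H^N$ for $t\ge0$, and $D(t)\lesssim t^{-1+\ve}$ for $t\ge1$ and every $\ve>0$.
\end{theorem}

Its proof has three steps. We first show that $\|u(t)\|_\infty\to0$. For this we localize Tao's monotonicity formula \cite{Tao}, as Dodson did in \cite{Do}, but at a scale which varies with time. Next we prove an interaction Morawetz estimate, in the spirit of \cite{PV}, which pairs the mass density with the $H^2$ density of the mKdV hierarchy. Finally we use this estimate to control the errors in an analogue of the pseudo-conformal law \cite{GV}. The quantity $Ju$ is a variant of the vector field of \cite{HN}.

For the second fact, we show that the transmission coefficient is almost conserved at distance slightly less than $1/t$ from the real axis. Since $u(t)$ essentially occupies an interval of length $t$, this information can be carried to the axis.

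The exponent $10$ in \eqref{H} comes from the method and we do not expect it to be optimal. In particular, the cubic-quintic equation is not covered.\\[5pt]
\noindent{\bf Outline.} Section 2 recalls the RH problem for the mKdV equation and gives estimates with explicit dependence on the scattering data. Section 3 contains the two Morawetz estimates. Theorems \ref{apriori} and \ref{main} are proved in Sections 4 and 5. The algebraic identities are verified in the Appendix.\\[5pt]
\noindent{\bf Notation and terminology.} We put $\<y\>=(1+y^2)^{1/2}$, $\|\cdot\|_p=\|\cdot\|_{L^p(\R)}$ and $A(t):=\|u(t)\|_\infty$. Unless stated otherwise, the constants in $\lesssim$ and $\sim$ may depend on $g$, $u_0$ and the exponents involved. A bound by $t^{\gamma+}$ means a bound by $t^{\gamma+\ve}$ for every $\ve>0$. The Hardy spaces of the two half-planes are $\mathbb H_\pm\subset L^2(\R)$. We write $\CC$ for the Cauchy integral over $\R$ and $\CC_\pm$ for its boundary values, so that $\CC_+-\CC_-=1$. Finally, $\sigma_1,\sigma_3$ are the Pauli matrices and $E_{12},E_{21}$ are the off-diagonal matrix units.

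\section{The RH approach for the mKdV equation}
For real $u\in L^1(\R)$ and $\mathrm{Im}\,z\ge0$, the system $\psi_x=(-iz\sigma_3+u\sigma_1)\psi$ has Jost solutions $e^{-izx}m^-(x,z)$ and $e^{izx}m^+(x,z)$, where $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to\infty$. The function $a=a[u]:=\det(m^-,m^+)$ is bounded and holomorphic in the upper half-plane, and $|a|\ge1$. The reflection coefficient
\[
R[u](k):=a(k)^{-1}\lim_{x\to\infty}e^{-2ikx}m^-_2(x,k),\qquad k\in\R,
\]
satisfies $1-|R|^2=|a|^{-2}$ and $R(0)=\tanh\int u\,dx$.

Let $\Y$ consist of those $r\in H^1(\R)$ for which $r(-k)=\ov{r(k)}$, $\|r\|_\infty<1$ and $k^Nr\in L^2$ for all $N$. We call a subset of $\Y$ \emph{bounded} if each of these norms is bounded on it and $\|r\|_\infty$ stays away from one. We use the following classical facts (see \cite{Zh} for the first one and \cite{FT}, \cite{DZ93} for the others).

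\smallskip
\noindent(S1) The map $R:\X\to\Y$ is a homeomorphism under which bounded sets correspond to bounded sets.

\smallskip
\noindent(S2) We have $a[S^0_tu]=a[u]$ and $R[S^0_tu]=e^{8ik^3t}R[u]$. For $N\ge0$, the integral $\int k^{2N}\ln|a|\,dk$ is a constant multiple of $H_N(u)=\|\partial_x^Nu\|_2^2+\int P_N\,dx$. Here $P_N$ is a polynomial in $u,\dots,\partial_x^{N-1}u$ whose terms have degree at least four, and for $N\ge2$ it is at most quadratic in $\partial_x^{N-1}u$. In particular, $\|\<k\>^NR[u]\|_2$ is bounded in terms of $\|u\|_{H^N}$.

\smallskip
\noindent(S3) Let $u\in\X$ and $t\ge1$. Write $R[u]=re^{8ik^3t}$ and $\theta:=8k^3t+2kx$. Define $M:=(m^-/a,\,m^+)$ in the upper half-plane and $M(z):=\sigma_1\ov{M(\bar z)}\sigma_1$ in the lower one. Then $M_\pm-I\in\mathbb H_\pm$ and
\begin{equation}\label{RH}
M_+=M_-V,\quad V:=\begin{pmatrix}1-|r|^2&-\bar re^{-i\theta}\\ re^{i\theta}&1\end{pmatrix},\quad u(x)=-\frac1\pi\int(M_+-M_-)_{12}\,dk .
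\end{equation}
The last expression equals $2i\lim_{z\to i\infty}zM_{12}(z)$. The jump relation is equivalent to
\begin{equation}\label{jost}
m^-/a=\sigma_1\ov{m^+}+re^{i\theta}m^+,\qquad k\in\R.
\end{equation}

Norms of $M$ always refer to the boundary values $M_\pm$ as functions of $k$. In the next two statements, $r,\tilde r\in\Y$ satisfy
\begin{equation}\label{rho}
\|r\|_\infty,\|\tilde r\|_\infty\le\varrho<1,\qquad \|r\|_1,\|\tilde r\|_1\le C_0,
\end{equation}
a tilde marks the objects built from $\tilde r$, and the constants depend only on $\varrho$, $C_0$ and $\ve\in(0,1)$.

\begin{lemma}\label{l2}
If $N_\pm\in\mathbb H_\pm$ and $N_+=N_-V+G$, then $\|N_\pm\|_2\lesssim\|G\|_2$. Moreover $\|M-I\|_2\lesssim1$ and
\begin{gather}
\|\partial_kM\|_2\lesssim\|M\|_\infty\|r'\|_2+(t+|x|)\|\<k\>^2r\|_{L^2\cap L^\infty},\label{dM}\\
\|M-\tilde M\|_2+|u(x)-\tilde u(x)|\lesssim\|r-\tilde r\|_{L^1\cap L^\infty}.\label{lip}
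\end{gather}
\end{lemma}
\begin{proof}
The spaces $\mathbb H_\pm$ are orthogonal and $V+V^*\ge2(1-\varrho^2)I$. Hence
\[
0=\mathrm{Re}\int\mathrm{tr}\,N_+N_-^*\,dk\ge(1-\varrho^2)\|N_-\|_2^2-\|G\|_2\|N_-\|_2,
\]
which is the first claim. We apply it to $M-I$, to $\partial_kM$ and to $M-\tilde M$, with $G$ equal to $V-I$, $M_-V'$ and $\tilde M_-(V-\tilde V)$, respectively. Difference quotients show in the same way that $\partial_kM_\pm\in\mathbb H_\pm$. The bound on $u-\tilde u$ then follows from \eqref{RH}, because $M_+-M_-=M_-(V-I)$.
\end{proof}

The following proposition adapts the $L^2$ argument of \cite{DZ02} to the cubic phase. We need a version in which only an approximation $\tilde r$ of $r$ is regular.

\begin{proposition}\label{point}
We have $|u(x)|\lesssim\lambda+\lambda^{2-\ve}\|\tilde r'\|_2^2+\|r-\tilde r\|_1^{1-\ve}$.
\end{proposition}
\begin{proof}
Let $k_0:=(\max(-x,0)/12t)^{1/2}$ and $\Sigma:=[-k_0,k_0]$. Define
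\[
\delta:=\exp\CC\big(1_\Sigma\ln(1-|r|^2)\big),\qquad\Theta:=\delta_+\delta_-,\qquad\omega:=r\Theta^{-1}e^{i\theta}.
\]
Then $\delta^{\pm1}$ are bounded and $|\Theta|=1$. The jump matrix of $\hat M:=M\delta^{-\sigma_3}$ is $\hat V=(I+w_-)(I+w_+)$, where
\[
w_+:=\omega E_{21}\ \text{ off }\Sigma,\qquad w_+:=-\bar\omega E_{12}\ \text{ on }\Sigma,\qquad w_-:=-w_+^* .
\]
Since $w_\pm^2=0$, we can write $\hat M_\pm=(I+\mu)(I\pm w_\pm)$. With $w:=w_++w_-$ this gives $u(x)=-\pi^{-1}\int(w+\mu w)_{12}\,dk$.

Put $G:=\CC_-w_++\CC_+w_-$ and $\tau:=\|\CC_-w_+\|_2=\|\CC_+w_-\|_2$. The functions
\[
N_\pm:=\hat M_\pm-I-\CC_\pm w=\mu(I\pm w_\pm)-G
\]
belong to $\mathbb H_\pm$ and satisfy $N_+=N_-\hat V+G(\hat V-I)$. Lemma \ref{l2}, applied to $N\delta^{\sigma_3}$, yields $\|N_\pm\|_2\lesssim\tau$. Now $\mu w_\pm=N_\pm w_\pm+Gw_\pm$. The matrix $Gw_\pm$ is diagonal, and $\int N_\pm w_\pm=\mp\int N_\pm\,\CC_\mp w_\pm=O(\tau^2)$. Therefore
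\begin{equation}\label{red}
|u(x)|\lesssim\Big|\int\omega\,dk\Big|+\tau^2 .
\end{equation}
The boundedness of $\CC_\pm$ on $L^p$, with $1/p=1-\ve$, gives
\[
\|\omega-\tilde\omega\|_2^2\lesssim\|\omega-\tilde\omega\|_1\le\|r-\tilde r\|_1+\|\tilde r\|_{p'}\|\Theta-\tilde\Theta\|_p\lesssim\|r-\tilde r\|_1^{1-\ve}.
\]
So it suffices to estimate the right side of \eqref{red} when $r=\tilde r$.

Let $d:=\mathrm{dist}(k,\{\pm k_0\})$. For $d\ge\lambda$ the formula $\theta'=24tk^2+2x$ shows that
\[
|\theta'|\gtrsim d\lambda^{-2}+d^2,\qquad|\theta''|\lesssim|\theta'|/d,
\]
and that $\theta'$ is negative on $\Sigma$ and positive off $\Sigma$. Differentiating the Cauchy integral, we get $|(r\Theta^{-1})'|\lesssim d^{-1}+\gamma$, where $\gamma\ge0$ and $\|\gamma\|_2\lesssim\|r'\|_2$. Let $\zeta$ be a cutoff with $\zeta=0$ for $d\le\lambda$, $\zeta=1$ for $d\ge2\lambda$ and $|\zeta'|\lesssim1/\lambda$. The part $(1-\zeta)\omega$ contributes $O(\lambda)$ to \eqref{red}. For the other part, an integration by parts gives
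\[
\Big|\int\zeta w_+e^{iyk}\,dk\Big|\lesssim\int_{d\ge\lambda}\frac{d^{-1}+\gamma}{|\theta'|+y}\,dk,\qquad y\ge0 .
\]
For $y=0$ we obtain $|\int\zeta\omega|\lesssim\lambda+\lambda^{3/2}\|r'\|_2$. The Plancherel theorem and the Minkowski inequality in $y$ give
\[
\|\CC_-(\zeta w_+)\|_2\lesssim\int_{d\ge\lambda}(d^{-1}+\gamma)|\theta'|^{-1/2}dk\lesssim\lambda^{1/2}+\lambda\sqrt{\ln(2/\lambda)}\,\|r'\|_2 .
\]
Inserting these bounds in \eqref{red} completes the proof.
\end{proof}

We turn to estimates which do not assume \eqref{rho}. Let $s^-:=m^-_2/m^-_1$ and $s^+:=m^+_1/m^+_2$. Then $|s^\pm|<1$ and, for every $x$,
\begin{equation}\label{fact}
a=m_1^-m_2^+(1-s^-s^+),\qquad m_1^-=a[u1_{(-\infty,x)}],\qquad m_2^+=a[u1_{(x,\infty)}].
\end{equation}

\begin{lemma}\label{strip}
Let $u\in\X$ and $\eta>0$.

{\rm(a)} If $\mathrm{Im}\,z=\eta$, then $|s^\pm|/(1-|s^\pm|^2)\le\|u\|_\infty/(2\eta)$.

{\rm(b)} Let $\tau:=\|u\|_{L^1(|x|>X)}\le1/4$, and let $\Phi$ be either $a$ or $m_1^-(x,\cdot)m_2^+(x,\cdot)$. Then, with an absolute constant $C$,
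\[
\sup_{\R}|\Phi|\le e^{4X\eta+C\tau}\sup_{\R+i\eta}|\Phi| .
\]
\end{lemma}
\begin{proof}
The function $s=s^-$ vanishes at $-\infty$ and solves $s_x=2izs+u(1-s^2)$. Thus
\[
\partial_x|s|^2=-4\eta|s|^2+2u\,(1-|s|^2)\,\mathrm{Re}\,s .
\]
The right side is negative wherever the bound in (a) fails. This proves (a) for $s^-$, and the case of $s^+$ is symmetric.

The Riccati equation and the identity $\partial_x\ln m_1^-=us^-$ also show that $|s^-|\le2\|u\|_{L^1(-\infty,x)}$ and $\ln|m_1^-|\le\|u\|_{L^1(-\infty,x)}$. Analogous bounds hold for $s^+$ and $m_2^+$. Let $\Phi_X$ be the function $\Phi$ of the potential $u1_{[-X,X]}$. We apply \eqref{fact} at the points $\pm X$, either to $u$ or to its restrictions to the two half-lines, and obtain $|\Phi/\Phi_X|=e^{O(\tau)}$ for $\mathrm{Im}\,z\ge0$. By the Volterra series, $\Phi_X(z)=\int e^{iz\xi}d\sigma(\xi)$ for a finite measure $\sigma$ on $[0,4X]$. Hence $e^{-4iXz}\Phi_X(z)$ is bounded for $\mathrm{Im}\,z\le\eta$, and (b) follows from the maximum principle in this half-plane.
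\end{proof}

\section{Interaction Morawetz estimates}
From now on $u(t)=S_tu_0$ is a nonzero solution in $\X$. Let $F(u):=\int_0^uf$ and $\LL:=\partial_t+\partial_x^3$. The mass and energy densities $\rho:=u^2$ and $e:=\frac12u_x^2+F$ satisfy $\LL\rho=\partial_xj_0$ and $\LL e=\partial_xj_1$, where
\[
j_0:=3u_x^2+2(uf-F),\qquad j_1:=\tfrac32u_{xx}^2+2f'u_x^2+\tfrac12f^2 .
\]
By \eqref{H} we have $0<F\le uf/3$ for $u\ne0$. Thus $u$ is bounded in $H^1$, and $F\sim uf\sim u^4$ on the range of $u$.

\begin{proposition}\label{zero}
We have $A(t)\to0$ as $t\to\infty$.
\end{proposition}
\begin{proof}
Let $\varphi:=f+2F/u$ and $\Psi(u):=\int_0^u\varphi$. By \eqref{H},
\[
2f'-\varphi'=f'-2f/u+2F/u^2\gtrsim u^2,\qquad\tfrac12f^2-\tfrac16\varphi^2\ge\tfrac1{27}f^2\gtrsim u^6 .
\]
For a constant $\beta$, put $B:=3u_{xx}+\beta u-\varphi$ and $K:=B^2+u^2u_x^2+u^6$. Expanding, we find that
\begin{align}
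j_1-\beta e-\tfrac\beta6j_0+\tfrac{\beta^2}6\rho&=\tfrac16B^2+(2f'-\varphi')u_x^2+\tfrac12f^2-\tfrac16\varphi^2-(\tfrac\beta2\rho-\Psi)_{xx},\label{i1}\\
\beta u^4&=u^3B+9u^2u_x^2+u^3\varphi-\tfrac34(u^4)_{xx},\label{i2}\\
6e-\beta\rho&=-uB+6F-u\varphi+\tfrac32\rho_{xx}.\label{i3}
\end{align}
Let $\ell(t)\ge1$ be a Lipschitz function with $|\ell'|\le\ell^{-3/2}$. In this proof a bar denotes the average $\ov p(s):=\pi^{-1}\int p(s+\ell y)\,\mathrm{sech}\,y\,dy$, and $\ov{yp}$ is the same integral with an additional factor $y$. The functional
\[
I(t):=\iint_{s<s'}\ov e(s)\,\ov\rho(s')\,ds\,ds'
\]
is bounded. When we differentiate it, the third order terms cancel and
\begin{equation}\label{dI}
I'=\int(\ov\rho\,\ov{j_1}-\ov e\,\ov{j_0})\,ds+\ell'\int(\ov\rho\,\ov{ye}-\ov e\,\ov{y\rho})\,ds .
\end{equation}
For each $s$ we choose $\beta:=6\ov e/\ov\rho$. Averaging \eqref{i1} and \eqref{i2}, and using $\ov{u^4}\ge\ov\rho^{\,2}$, we get
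\[
\ov\rho\,\ov{j_1}-\ov e\,\ov{j_0}\ge c\,\ov\rho\,\ov K-C\ell^{-2}\ov\rho\,\ov e,\qquad\ov\rho\,\ov e\lesssim\ov K+\ell^{-2}\ov e .
\]
Where $\ell^2\ov\rho$ exceeds a large constant, the second inequality shows that the error term in the first one is at most $\frac c2\ov\rho\,\ov K$. Elsewhere this term is $O(\ell^{-4}\ov e)$. Next, \eqref{i3} and the Cauchy-Schwarz inequality give
\[
|\ell'|\,|\ov\rho\,\ov{ye}-\ov e\,\ov{y\rho}|\le\tfrac c4\,\ov\rho\,\ov K+C\ell^{-3}\,\ov\rho\;\ov{(1+y^2)\rho}.
\]
Since $\ov\rho\lesssim1/\ell$, the equality \eqref{dI} implies
\begin{equation}\label{mono}
I'\ge\frac c4\int\ov\rho\;\ov{u^6}\,ds-C\ell^{-4},
\end{equation}
with constants independent of the function $\ell$.

Suppose that $A(t_n)\ge2\alpha>0$, where $t_{n+1}\ge t_n+1$. The solution is bounded in $H^1$ and $u_t$ is bounded in $H^{-2}$, so $u$ is uniformly continuous in $(t,x)$. Therefore $|u|\ge\alpha$ on a square of fixed size which begins at time $t_n$. We take
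\[
\ell(t):=\big(\ell_0^{5/2}+\mathrm{dist}(t,\{t_n\})\big)^{2/5},\qquad\ell_0\ge1 .
\]
Then \eqref{mono} gives $I(t_{n+1})-I(t_n)\ge c_\alpha\ell_0^{-1}-C\ell_0^{-3/2}$ for all $n$. For large $\ell_0$ this contradicts the boundedness of $I$.
\end{proof}

Fix $t_0\ge2$ such that $A(t)\le\ve_0$ for $t\ge t_0$, where $\ve_0\in(0,1)$ is small in terms of $g$ and $\|u_0\|_{H^1}$. We define
\begin{gather*}
h:=\tfrac12u_{xx}^2+5u^2u_x^2+u^6+\tfrac56g'(u)u_x^2,\\
\mathfrak m:=u^4u_{xx}^2+u^2u_x^4+u^{10},\qquad\MM(t):=\int\mathfrak m\,dx .
\end{gather*}
For $t\ge t_0$ we have $h\sim u_{xx}^2+u^2u_x^2+u^6$. In the Appendix we find $j_2$, $\NN$ and $P$ such that
\begin{gather}
\LL h=\partial_xj_2+\NN,\qquad|\NN|\lesssim u^6|u_x|^5+u^{10}|u_x|^3,\label{Lh}\\
\rho j_2-hj_0-\tfrac12(uu_x^3)_t\ge\tfrac12\mathfrak m+P_x+\tfrac32(uu_x^2u_{xx})_{xx},\label{pos}
\end{gather}
where $|P|\lesssim|uu_x|h+|u_x^3u_{xx}|$. Integrating the derivatives of $u^9$ and $u^3u_x^3$, we see that $A^9+\|uu_x\|_\infty^3\lesssim\MM$. Consequently
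\begin{equation}\label{Nest}
\|\NN\|_1\lesssim A\,\MM\int u^2u_x^2\,dx .
\end{equation}

\begin{proposition}\label{mor}
{\rm(a)} We have $\int_{t_0}^\infty\MM\,dt<\infty$.

{\rm(b)} Let $T\ge t_0$ and $\nu\ge T^{-1/2}$. If
\[
\int_\R u^2u_x^2\,dx+\int_{-2\nu T}^\infty h\,dx\lesssim\nu^2\quad\text{for }T\le t\le2T,
\]
then $\int_T^{2T}\int_{-\nu T}^\infty u^{10}\,dx\,dt\lesssim\nu^2$.
\end{proposition}
\begin{proof}
Let $\mathbf h(x):=\int_x^\infty h$. For a smooth nondecreasing $\chi:\R\to[0,1]$ we put $I_\chi:=\int\chi(\rho\mathbf h+\frac12uu_x^3)\,dx$. By \eqref{Lh},
\[
\frac d{dt}\int\chi\rho\mathbf h=\int\Big[\chi(hj_0-\rho j_2)+\chi\rho\int_x^\infty\NN-\chi'j_0\mathbf h+3\chi'\rho_xh+\chi'''\rho\mathbf h\Big]dx .
\]
Since $\chi'j_0\mathbf h\ge0$, the inequality \eqref{pos} gives
\begin{equation}\label{Ichi}
I_\chi'+\frac12\int\chi\mathfrak m\lesssim\|\NN\|_1+\int\Big[\chi'\big(|uu_x|h+|u_x^3u_{xx}|\big)+|\chi''uu_x^2u_{xx}|+|\chi'''|\rho\mathbf h\Big].
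\end{equation}

Take first $\chi=1$ and write $H:=\int h\,dx$. We have $|I_1|\lesssim1+H$ and $|H'|\le\|\NN\|_1\lesssim\ve_0\MM$. Hence
\[
\int_{t_0}^t\MM\le C(1+H(t_0))+C\ve_0\int_{t_0}^t\MM,
\]
where $C$ depends only on $g$ and $\|u_0\|_{H^1}$. This proves (a).

In view of (a), we may assume in (b) that $\nu\le1$. Let $L:=\nu T$, and choose $\chi$ equal to $0$ for $x\le-2L$ and to $1$ for $x\ge-L$, with $|\chi^{(n)}|\lesssim L^{-n}$. On the half-line $x>-2L$ we have $\|u\|_2\lesssim1$ and $\|u_{xx}\|_2\lesssim\nu$. The Gagliardo-Nirenberg inequalities on this half-line give
\[
\|u_x\|_2\lesssim\nu^{1/2},\qquad\|u\|_\infty\lesssim\nu^{1/4},\qquad\|u_x\|_\infty\lesssim\nu^{3/4}.
\]
Thus $|I_\chi|\lesssim\nu^2$. By \eqref{Nest}, the right side of \eqref{Ichi} is bounded by a multiple of
\[
\nu^2\MM+L^{-1}\nu^3+L^{-2}\nu^{5/2}+L^{-3}\nu^2\lesssim\nu^2(\MM+T^{-1}).
\]
It remains to integrate over $[T,2T]$.
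\end{proof}

\section{Proof of Theorem \ref{apriori}}
We start with the higher Sobolev norms.

\begin{lemma}\label{sob}
Suppose that $A\le\ve_0$ on a time interval and that $\int A^6dt\le C_1$ over this interval. Then $\|u(t)\|_{H^N}$ is bounded there in terms of $g$, $N$, $C_1$ and its value at any one point of the interval.
\end{lemma}
\begin{proof}
The case $N\le1$ follows from the conservation laws. For $N=2$ we use \eqref{Lh}, which gives $|H'|\lesssim A^6(1+\|u_x\|_\infty^3)\lesssim A^6(1+H)$.

Let $N\ge3$ and assume the claim for $N-1$. Then $H_N=\|\partial_x^Nu\|_2^2+O(1)$, and by (S2) only the term $g(u)_x$ of the equation contributes to $\frac d{dt}H_N$. The Moser inequality gives $\|g(u)\|_{H^N}+\|g'(u)\|_{H^N}\lesssim A^8\|u\|_{H^N}$. Hence the contribution of $P_N$ is $O(A^8\|u\|_{H^N})$. For the leading term, the usual commutator estimate yields
\[
\Big|\int\partial_x^Nu\;\partial_x^N(g'(u)u_x)\Big|\lesssim\|g'(u)_x\|_\infty\|u\|_{H^N}^2+\|u_x\|_\infty\|g'(u)\|_{H^N}\|u\|_{H^N},
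\]
which is $O(A^8\|u\|_{H^N}^2)$. The Gronwall inequality ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
For $t\ge t_0$ we consider
\[
Q(t):=\int(x^2\rho+12\,txe+18\,t^2h)\,dx .
\]
For $g=0$, expanding $\|Ju\|_2^2$ shows that $Q=t^2D$. In general there are additional terms containing $g$. If $\Gamma$ is smooth and $\Gamma(u)=O(u^{11})$, then the substitution $xu=Ju+3tu_{xx}-3tu^3$ and an integration by parts give $\int x\Gamma(u)\,dx=O(A^7tD)$. Therefore $Q=t^2D(1+O(A^7))$.

We also have $12e-2j_0=16F-4uf=O(u^{11})$, so that
\begin{align*}
Q'&=\int\big[x(12e-2j_0)+t(36h-12j_1)+18t^2\NN\big]dx\\
&=t\int(36u^2u_x^2+12u^6)\,dx+O(A^7tD+\MM t^2D).
\end{align*}
Consequently the function $Z:=1+Q/t\sim1+tD$ satisfies
\begin{equation}\label{dZ}
Z'\le3\int u^6\,dx+C(A^7/t+\MM)Z .
\end{equation}
The coefficient of $Z$ is integrable, since $A^7/t\lesssim\MM+t^{-9/2}$. It remains to control the first term.

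Multiplying $Ju$ by $x_+u$ and by $u^3$, we find that
\begin{align*}
\int x_+u\,Ju&=\|x_+u\|_2^2+3t\int x_+(u_x^2+u^4)-\tfrac32t\,u(t,0)^2,\\
\int u^3Ju&=\int xu^4+t\int(9u^2u_x^2+3u^6).
\end{align*}
The first identity gives $\|x_+u\|_2^2+t\int x_+u^4\lesssim tZ$. Together with the second one, it gives $\int|x|u^4\,dx\lesssim Z$. Expressing $u_{xx}$ through $Ju$, we also get
\[
\int_{-2L}^\infty h\,dx\lesssim Z/t+L^2/t^2,\qquad L>0 .
\]
Let $Z_T:=\max_{[T,2T]}Z$ and $\nu_0:=(Z_T/T)^{1/2}$. We have just checked that Proposition \ref{mor}(b) applies to every $\nu\ge\nu_0$. Given a small $\ve>0$, we split $\int_T^{2T}\int u^6\,dx\,dt$ into three parts.
\begin{itemize}
\item The set where $u^2\le\ve|x|/T$ contributes $O(\ve Z_T)$, by the bound on $\int|x|u^4$.
\item The set where $|x|\le\nu_0T$ contributes at most $(\iint u^2)^{1/2}(\iint u^{10})^{1/2}\lesssim Z_T^{1/2}$.
\item The rest is covered by $O_\ve(\ln T)$ sets on which $\nu T/2<|x|\le\nu T$ and $u^2>\ve\nu/2$, where $\nu_0\le\nu\le2/\ve$. Each of them contributes at most $4(\ve\nu)^{-2}\iint u^{10}\lesssim\ve^{-2}$.
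\end{itemize}
Integrating \eqref{dZ}, we conclude that $Z_T\le Z(T)+C\ve Z_T+C_\ve\ln T$ for large $T$. Iteration over dyadic $T$ gives $Z(t)\lesssim t^{C'\ve}$, with $C'$ independent of $\ve$. Hence $D\lesssim t^{-1+}$. Finally $A^5\lesssim\int u^4|u_x|\,dx\lesssim D$, that is,
\begin{equation}\label{fifth}
A(t)\lesssim t^{-1/5+}.
\end{equation}
Thus $A^6$ is integrable and Lemma \ref{sob} bounds all Sobolev norms.
\end{proof}

\section{Proof of Theorem \ref{main}}
Let $r(t):=e^{-8ik^3t}R[u(t)]=R[S^0_{-t}u(t)]$. By interpolation, all derivatives of a function in $\X$ are integrable, and $u$ is a $C^1$ curve in $L^1$. We differentiate the Wronskians of the Jost solutions in $t$. By (S2), only $g(u)_x$ contributes, and we obtain the standard perturbation formulas (compare \cite{KN}, \cite{DZ02})
\begin{equation}\label{var}
\partial_t\ln a=\int g(u)_x\,\frac{s^--s^+}{1-s^-s^+}\,dx,\qquad\partial_tr=e^{-8ik^3t}\int g(u)_x\,\Pi_-\,dx .
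\end{equation}
Here $\Pi_\pm:=\psi_1^2\pm\psi_2^2$ and $\Pi_0:=2\psi_1\psi_2$, with $\psi:=e^{-ikx}m^-/a$. These functions satisfy
\[
\partial_x\Pi_-=-2ik\Pi_+,\qquad\partial_x\Pi_+=-2ik\Pi_-+2u\Pi_0,\qquad\partial_x\Pi_0=2u\Pi_+ .
\]
Put $g_1(u):=u\int_0^usg'(s)\,ds$ and $E:=g(u)_{xxx}-4g_1(u)_x$. Three integrations by parts give $8ik^3\int g(u)_x\Pi_-=-\int(E_x\Pi_++2uE\Pi_0)$, and hence
\begin{equation}\label{ode}
\partial_tr=\mathbf F(t,r):=\frac{e^{-8ik^3t}}{1-8ik^3}\int\big(g(u)_x\Pi_-+E_x\Pi_++2uE\,\Pi_0\big)\,dx .
\end{equation}
Let $\mathbf g:=|g(u)_x|+|E_x|+|uE|$. Recall that $m^-/a$ is the first column of $M_+$. Whenever $\|M-I\|_2\lesssim1$, the formula \eqref{ode} therefore implies
\begin{equation}\label{Fest}
\begin{gathered}
\|\mathbf F\|_1\lesssim\int\mathbf g\,dx,\qquad\|\mathbf F\|_\infty\lesssim\int\mathbf g\,\|M\|_\infty^2\,dx,\\
\|\partial_k\mathbf F\|_2\lesssim\int\mathbf g\,\|M\|_\infty\big(t+|x|+\|\partial_kM\|_2\big)\,dx .
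\end{gathered}
\end{equation}

\begin{lemma}\label{tail}
For every $\gamma>0$ we have $\|u(t)\|_{L^1(|x|>t^{1+\gamma})}\lesssim t^{-\gamma/4}$. If $A\lesssim t^{-\sigma+}$ with $\sigma\in[1/5,1/3]$, then
\[
\int(1+|x|/t)\,\mathbf g\,dx\lesssim t^{-1-5\sigma+}.
\]
\end{lemma}
\begin{proof}
Let $n(X):=\|u\|_{L^2(|x|>X)}$. By Theorem \ref{apriori} and interpolation on half-lines, each derivative of $u$ is $O(n(X)^{1-\ve})$ in $L^2\cap L^\infty$ of the set $|x|>X$. The definition of $Ju$ then gives $Xn(X)\le\|Ju\|_2+Ct\,n(X)^{1-\ve}$, so
\[
n(X)\lesssim t^{1/2+}X^{-1}+(t/X)^{1/\ve}\qquad\text{for every }\ve\in(0,1).
\]
The first claim follows by summing $X^{1/2}n(X)$ over dyadic $X\ge t^{1+\gamma}$.

The function $\mathbf g$ is bounded by the $x$-derivatives of $g(u)$ and $g_1(u)$ of orders one to four. The first derivatives have $L^1$ norm $O(A^5D)$, and all higher ones are bounded in $L^1$. Interpolation gives $\int\mathbf g\lesssim t^{-1-5\sigma+}$. On the set $|x|>t^{1+\gamma}$ each term of $\mathbf g$ is bounded by $|u|$ times a product of nine functions, each of size $t^{-1/2+}$ in $L^2\cap L^\infty$. Since $\|xu\|_2\lesssim\|Ju\|_2+t\lesssim t$, this set contributes $O(t^{-4})$ to the weighted integral. As $\gamma$ is arbitrary, the second claim follows.
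\end{proof}

\begin{proposition}\label{bounda}
We have $\sup_{t\ge1}\|r(t)\|_\infty<1$. If $A\lesssim t^{-\sigma+}$ with $\sigma\in[1/5,1/3]$, then $\|M\|_\infty^2\lesssim t^{1-\sigma+}$ uniformly in $x$.
\end{proposition}
\begin{proof}
Let $T$ be large, $t\in[T,2T]$ and $\eta:=T^{-11/10}$. By \eqref{var}, \eqref{fifth} and Lemmas \ref{strip}(a) and \ref{tail},
\[
|\partial_t\ln a(t,k+i\eta)|\le\eta^{-1}A\,\|g(u)_x\|_1\lesssim T^{11/10}\,T^{-11/5+}.
\]
We integrate this from $T$ to $t$. At time $T$ we use the maximum principle in the upper half-plane, and at time $t$ we use Lemma \ref{strip}(b) with $X=t^{21/20}$. The result is
\[
\sup_\R\ln|a(t,\cdot)|\le\sup_\R\ln|a(T,\cdot)|+CT^{-1/80}.
\]
The errors are summable over dyadic $T$. Thus $a$ is bounded uniformly in $t$, which is the first claim.

By \eqref{jost} we now have $|m^-|\sim|m^+|$ on the real axis, so $|M_\pm|^2\lesssim|m_1^-m_2^+|$ there. On the line $\mathrm{Im}\,z=1/X$, the formula \eqref{fact} and Lemma \ref{strip}(a) give $|m_1^-m_2^+|\lesssim1+AX$. The second claim follows from Lemma \ref{strip}(b) with $X=t^{1+\gamma}$, $\eta=1/X$ and $\gamma>0$ arbitrary.
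\end{proof}

We write $\|r\|_*:=\|r\|_{H^1}+\|r\|_1$.

\begin{proposition}\label{limit}
The set $\{r(t):t\ge1\}$ is bounded in $\Y$. As $t\to\infty$, $r(t)$ converges in $\Y$ to some $r_+$, and $\|r(t)-r_+\|_{L^1\cap L^\infty}\lesssim t^{-1+}$.
\end{proposition}
\begin{proof}
By (S2) and Theorem \ref{apriori}, all the norms $\|\<k\>^Nr(t)\|_2$ are bounded. In view of Proposition \ref{bounda}, the condition \eqref{rho} holds uniformly in $t$. Put $Y(t):=1+\|\partial_kr(t)\|_2$, which is locally bounded by (S1). Integrating the derivative of $\<k\>^{2N}|r|^2$ gives $\|\<k\>^Nr\|_\infty^2\lesssim Y$ for all $N$. Since $|r|\le1$, it follows that $\|\<k\>^2r\|_\infty\lesssim Y^\ve$ for every $\ve>0$.

Suppose that $A\lesssim t^{-\sigma+}$ with $\sigma\in[1/5,1/3]$. We insert \eqref{dM}, Lemma \ref{tail} and Proposition \ref{bounda} into \eqref{Fest} and obtain
\begin{equation}\label{rates}
\begin{gathered}
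\|\partial_tr\|_1\lesssim t^{-1-5\sigma+},\qquad\|\partial_tr\|_\infty\lesssim t^{-6\sigma+},\\
\|\partial_k\partial_tr\|_2\lesssim t^{-6\sigma+}\,Y+t^{(1-11\sigma)/2+}\,Y^\ve .
\end{gathered}
\end{equation}
By \eqref{fifth} we may take $\sigma=1/5$. The coefficient of $Y$ is then integrable, and the Gronwall inequality gives $Y(t)\lesssim t^{2/5+}$. Moreover $\|r(t)-r(t^{1/3})\|_1\lesssim t^{-1/3+}$. Proposition \ref{point} with $\tilde r=r(t^{1/3})$ now yields
\[
A(t)\lesssim t^{-1/3}+t^{-2/3+4/15+}+t^{-1/3+}\lesssim t^{-1/3+}.
\]
Hence \eqref{rates} holds with $\sigma=1/3$, and the powers of $t$ in its last line become $-2+$ and $-4/3+$. Therefore $Y$ is bounded and $r(t)$ converges in the norm $\|\cdot\|_*$, at the stated rate in $L^1\cap L^\infty$. Convergence in the weighted $L^2$ norms follows by interpolation.
\end{proof}

To invert $\Omega$ we need one more estimate.

\begin{lemma}\label{holder}
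If $r,\tilde r$ lie in a bounded subset of $\Y$, then for $t\ge1$ and $\ve\in(0,1)$
\[
\|\mathbf F(t,r)-\mathbf F(t,\tilde r)\|_*\lesssim t^{-9/8}\|r-\tilde r\|_*^{1-\ve},
\]
with a constant depending only on $g$, $\ve$ and the subset.
\end{lemma}
\begin{proof}
We may assume that $\ve$ is small. Let $\Delta:=\|r-\tilde r\|_*$ and $p:=t+|x|$. By interpolation, $\|\<k\>^2(r-\tilde r)\|_{L^2\cap L^\infty}\lesssim\Delta^{1-\ve}$. The Sobolev inequality and \eqref{dM} give $\|M\|_\infty^2\lesssim1+\|\partial_kM\|_2\lesssim\|M\|_\infty+p$. Hence
\[
\|M\|_\infty\lesssim p^{1/2},\qquad\|\partial_kM\|_2\lesssim p,
\]
and the same holds for $\tilde M$. The difference $N:=M-\tilde M$ satisfies $\|N\|_2\lesssim\Delta$ and
\[
N_+'=N_-'V+N_-V'+\big(\tilde M_-(V-\tilde V)\big)' .
\]
By Lemma \ref{l2}, $\|N'\|_2\lesssim\|N\|_\infty+p\Delta^{1-\ve}$. Since $\|N\|_\infty^2\lesssim\Delta\|N'\|_2$, we get
\[
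\|N\|_\infty\lesssim p^{1/2}\Delta^{1-\ve},\qquad\|N'\|_2\lesssim p\,\Delta^{1-\ve}.
\]

By (S1) and (S2), the potentials $u$, $\tilde u$ are the values at time $t$ of mKdV solutions with data in a bounded subset of $\X$. So their Sobolev norms are bounded. Also $\|xu\|_2+\|x\tilde u\|_2\lesssim t$, because $\frac d{dt}\|xu\|_2^2=-2\int xj_0\lesssim\|xu\|_2$. Proposition \ref{point} and \eqref{lip} give $|u|+|\tilde u|\lesssim\lambda$ and $|u-\tilde u|\lesssim\Delta$. By interpolation on unit intervals, the derivatives obey the same bounds with exponents arbitrarily close to one.

Consequently the coefficients $g(u)_x$, $E_x$ and $uE$ in \eqref{ode} are $O(|u|\lambda^{8-\ve})$, and their differences are $O(\Delta^{1-\ve}(|u|+|\tilde u|)\lambda^{8-\ve})$. Estimating as in \eqref{Fest}, we obtain
\[
\|\mathbf F(t,r)-\mathbf F(t,\tilde r)\|_*\lesssim\Delta^{1-\ve}\int p^{3/2}(|u|+|\tilde u|)\lambda^{8-\ve}\,dx .
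\]
The integral over $|x|\le t$ is $O(t^{3/2}\int\lambda^{9-\ve}dx)=O(t^{-7/6+\ve})$. By the Cauchy-Schwarz inequality, the integral over $|x|>t$ is $O(t^{-2+\ve})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{limit} and (S1), the limit $\Omega(u_0)=R^{-1}[r_+]$ exists in $\X$. The intertwining relation follows from the definition of $\Omega$. The integrals of $u$ and $u^+$ agree because $r(t,0)=\tanh\int u_0\,dx$ for all $t$.

Proposition \ref{point} with $\tilde r=r=r(t)$ gives \eqref{sharp}, and \eqref{lip} gives the first bound in \eqref{conv}. For $W:=u-u^+$ we have $\|xW\|_2\lesssim t$ and
\begin{equation}\label{W}
\|W\|_2^3\lesssim\|W\|_\infty^2\|xW\|_2 .
\end{equation}
Thus $\|W\|_2\lesssim t^{-1/3+}$, and the second bound follows by interpolation.

We now show that $\Omega$ is onto. Fix $r_+\in\Y$, and let $\alpha>0$ be so small that $\|r\|_\infty$ stays away from one on the ball $\|r-r_+\|_*\le\alpha$. For $T>T_0$, where $T_0$ is large, let $u^T$ be the solution of \eqref{eq} with $r^T(T)=r_+$. Consider the maximal interval $[t_1,T]\subset[T_0,T]$ on which $r^T$ stays in this ball. There $\|u^T(t)\|_\infty\lesssim t^{-1/3}$ by Proposition \ref{point}. By Lemma \ref{sob} and (S2), $r^T(t)$ then lies in a bounded subset of $\Y$ which depends only on $r_+$ and $g$. Lemma \ref{holder} with $\tilde r=0$ gives
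\begin{equation}\label{back}
\|r^T(t)-r_+\|_*\lesssim t^{-1/8},\qquad t_1\le t\le T .
\end{equation}
Hence $t_1=T_0$ if $T_0$ is large enough, independently of $T$.

The functions $u^T(T_0)$ are bounded in $\X$. Along a sequence $T\to\infty$ they converge in every $H^N$ to an element $u(T_0)$ of $\X$. Let $u$ be the corresponding solution. For each $t\ge T_0$, the functions $u^T(t)$ converge to $u(t)$ in $L^2$, and also in $L^1$ because $\|xu^T(t)\|_2$ is bounded. Thus $r^T(t)\to r(t)$ uniformly. By \eqref{back}, $R[\Omega(u(0))]=r_+$.

Finally, let $u$ and $\tilde u$ be two solutions of \eqref{eq} with the same limit $r_+$. Put $\Delta(t):=\sup_{s\ge t}\|r(s)-\tilde r(s)\|_*$. Lemma \ref{holder} gives $\Delta(t)\lesssim t^{-1/8}\Delta(t)^{1-\ve}$ for every $\ve$, so $\Delta$ decays faster than any power of $t$. By \eqref{lip} and \eqref{W}, so does $\int\<x\>W^2dx$, where now $W:=u-\tilde u$.

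By \eqref{sharp} we have $\LL W=(qW)_x$ with $|q|\lesssim\lambda^2$. Let $y:=xt^{-1/3}$ and $\chi:=\<y\>-y>0$. Then $\chi_x=-t\lambda^4\chi$ and $|\chi_t|+|\chi_{xxx}|+|q\chi_x|\lesssim\chi/t$. Therefore
\[
\frac d{dt}\int\chi W^2\ge\int\chi\Big(3t\lambda^4W_x^2-C\lambda^2|WW_x|-\frac CtW^2\Big)\ge-\frac{C'}t\int\chi W^2 .
\]
The nonnegative function $t^{C'}\int\chi W^2dx$ is thus nondecreasing and tends to zero. Hence $W=0$, and $\Omega$ is injective.
\end{proof}

\section{Appendix}
We verify \eqref{Lh} and \eqref{pos} for $|u|\le\ve_0$. Here we abbreviate $u_n:=\partial_x^nu$ for $n\ge1$, and we use the rule $\LL(pq)=p\LL q+q\LL p+3(p_xq_x)_x$.

\begin{proof}[Proof of \eqref{Lh}]
If $g=0$, then
\begin{align*}
\LL(\tfrac12u_2^2)&=\tfrac32(u_3^2)_x+6u^2u_2u_3+36uu_1u_2^2+12u_1^3u_2,\\
\LL(u^2u_1^2)&=3\big((u_1^2+uu_2)^2\big)_x+uu_1(6u_2^2+6u_1u_3+36u^2u_1^2+12u^3u_2),\\
\LL(u^6)&=36u^7u_1+90u^4u_1u_2+120u^3u_1^3 .
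\end{align*}
Adding these with the weights $1,5,1$, we get $\LL h=\partial_xj$, where
\[
j:=\tfrac32u_3^2+18u^2u_2^2+60uu_1^2u_2+\tfrac{21}2u_1^4+75u^4u_1^2+\tfrac92u^8 .
\]
For general $g$, the difference $\LL h-\partial_xj$ is the sum of $10u^2u_1g(u)_{xx}+(10uu_1^2+6u^5)g(u)_x$ and the two expressions
\begin{align*}
u_2\,g(u)_{xxx}&=(\tfrac12g'u_2^2)_x+\tfrac52g''u_1u_2^2+g'''u_1^3u_2,\\
\LL(\tfrac56g'u_1^2)&=(\tfrac52g'u_2^2+5g''u_1^2u_2)_x-\tfrac52g''u_1u_2^2+\tfrac52g'''u_1^3u_2+\tfrac56g''''u_1^5\\
&\qquad+\tfrac53g'u_1f(u)_{xx}+\tfrac56g''f'u_1^3 .
\end{align*}
The terms with $g''u_1u_2^2$ cancel, and $6u^5g(u)_x$ is a derivative. We integrate by parts once in each of the remaining terms that is linear in $u_2$. This yields \eqref{Lh} with $\NN=-\frac1{24}g''''u_1^5+O(u^{10}|u_1|^3)$ and
\[
j_2=j+O\big(|u|^9u_2^2+|u|^7u_1^4+|u|^{15}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{pos}]
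We write $\equiv$ for equality up to terms $O(|u|^7\mathfrak m)$ and derivatives $P_x$ with $|P|\lesssim|uu_1|h+|u_1^3u_2|$. Let $U:=uu_3-u_1u_2$. Differentiating $u^3u_1^3$ and $u^4u_1u_2$, we find that
\begin{equation}\label{ibp}
u^3u_1^2u_2\equiv-u^2u_1^4,\qquad Uu^3u_1\equiv-u^4u_2^2+5u^2u_1^4 .
\end{equation}
The formula for $j_2$ gives
\[
\rho j_2-hj_0\equiv\tfrac32(u^2u_3^2-u_1^2u_2^2)+\tfrac{33}2u^4u_2^2-\tfrac{129}2u^2u_1^4+57u^6u_1^2+\tfrac32u^{10}.
\]
On the other hand,
\begin{align*}
(uu_1^3)_t&=(3uu_1^2u_t)_x-(2u_1^3+6uu_1u_2)u_t\\
&\equiv-3(uu_1^2u_2)_{xx}+6uu_1u_2u_3-6u_1^2u_2^2+24u^2u_1^4 .
\end{align*}
We combine these relations and use \eqref{ibp} to complete the square:
\begin{align*}
&\rho j_2-hj_0-\tfrac12(uu_1^3)_t-\tfrac32(uu_1^2u_2)_{xx}\\
&\qquad\equiv\tfrac32\big[U^2+11u^4u_2^2-51u^2u_1^4+38u^6u_1^2+u^{10}\big]\\
&\qquad\equiv\tfrac32\big[(U-\tfrac{21}4u^3u_1)^2+\tfrac12u^4u_2^2+\tfrac32u^2u_1^4+\tfrac{167}{16}u^6u_1^2+u^{10}\big].
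\end{align*}
The last expression is at least $\frac34\mathfrak m$. For small $\ve_0$ the terms $O(|u|^7\mathfrak m)$ are at most $\frac14\mathfrak m$ in absolute value, and \eqref{pos} follows.
\end{proof}

\end{document}
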